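\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pb}{\overline{\mathfrak{p}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fJ}{\mathfrak{J}}
\DeclareMathOperator{\DET}{DET}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ver}{ver}

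\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm}{Theorem}

\title{Noncommutative $p$-adic $L$-functions for CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11R23, 19B28, 11G40, 11F67}
\keywords{Iwasawa algebra, algebraic $K$-group, $p$-adic $L$-function, complex multiplication, Eisenstein cocycle, permutation character}

\begin{document}
\maketitle

\section*{Introduction}

Let $E$ be an elliptic curve over $\Q$ with complex multiplication by a field $k$ in which the prime $p$ splits. Twist its Hecke $L$-function by the finite order characters of $k$. By a classical theorem of Katz (\cite{Kz}) the central values, divided by a period and modified at $p$, are the integrals of these characters against a single measure.

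For a noncommutative Galois group $G$ the conjectures in \cite{CFKSV} and \cite{FK} predict that the twists by all Artin representations of $G$ are the determinants of a single class in $K_1$ of a localization of the Iwasawa algebra of $G$. With this in view Schneider and Venjakob (\cite{SV}) studied $K_1$ of Iwasawa algebras through the integral logarithm and the determinant map $\DET$, and they met the problem of recognizing the image of $\DET$. Kato (\cite{Kat}), Ritter and Weiss (\cite{RW}), and Kakde (\cite{Kak}) describe such images by congruences. For the Tate motive over totally real fields these congruences follow from the $q$-expansion principle for Hilbert modular forms.

Much less is known for elliptic curves. Bouganis and Venjakob (\cite{BV}) treat the extension $\Q(E[p^\infty])$ for a CM curve, where $G$ has an abelian subgroup of index two. Bouganis (\cite{Bo1}, \cite{Bo2}) and Kim (\cite{Kim}) prove, under additional hypotheses, the transfer congruence for extensions of CM fields, and \cite{Bo2} announces M\"obius--Wall congruences in that setting. But the layers of a general $p$-adic Lie extension are not CM fields, and then no Hilbert modular forms are available. As far as we know, the $p$-adic $L$-function of an elliptic curve over a number field has not been constructed for any group without an abelian open subgroup. In this paper we prove all the necessary congruences, for CM elliptic curves over arbitrary extensions, and we use them to construct such $p$-adic $L$-functions.

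We fix an odd prime $p$ and an isomorphism $\C \cong \C_p$. Let $O \subseteq \C_p$ be the ring of Witt vectors of $\Fb$, let $\overline{O}$ be its integral closure in $\C_p$, and put $\Lambda(G) := O[[G]]$. Let $k \subseteq \C$ be an imaginary quadratic field, with ring of integers $o_k$, in which $p = \p\pb$ splits; here $\p$ is the prime defined by $k \subseteq \C_p$. We choose an elliptic curve $E_0$ over $O$ with a basis $\omega_0$ of its invariant differentials whose period lattice has the form $\Omega o_k$.

Let $K/k$ be any finite extension. Let $\psi$ be a character of the finite ideles of $K$, with open kernel and values in $O[\frac1p]^\times$, which restricts to $N_{K/k}$ on $K^\times$. The Hecke character of any elliptic curve over $K$ with complex multiplication by $k$ is an example. Let $\Sigma$ be a finite set of finite places of $K$ containing those above $p$ and those where $\psi$ ramifies. For an Artin representation $\rho$ of $K$ unramified outside $\Sigma$ the number to be interpolated is
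\begin{equation*}
 \cL(\rho) := \frac{L_\Sigma(\psi^{-1} \otimes \rho,0)}{\Omega^{[K:k]\dim \rho}} \prod_{v | \p} \varepsilon_v(\psi \otimes \rho^\ast,1)\, \frac{L_v(\psi^{-1} \otimes \rho,0)}{L_v(\psi \otimes \rho^\ast,1)} \ .
\end{equation*}
In $L_\Sigma$ the Euler factors at $\Sigma$ are omitted. The local constants are formed with $e \circ \Tr$, for a fixed character $e$ of $\Q_p$ with kernel $\Z_p$, and with the selfdual measures.

Let $G$ be the Galois group of an extension of $K$ unramified outside $\Sigma$, and suppose that $G$ has an open pro-$p$ subgroup. We consider two hypotheses.
\begin{itemize}
 \item[(U)] For some open pro-$p$ subgroup $V \subseteq G$ the number $\cL(\Ind_V^G 1)$ is a $p$-adic unit.
 \item[($\mu$)] A quotient $\Gamma = G/H \cong \Z_p$ is given, and for some open pro-$p$ subgroup $V \subseteq G$ the measure $\chi \mapsto \cL(\chi \otimes \Ind_V^G 1)$ on $\Gamma$ is not divisible by $p$.
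\end{itemize}
The second is the counterpart of the hypothesis $\mu = 0$ in \cite{RW} and \cite{Kak}. Assume it, and put $\overline{\Lambda} := \overline{O} \otimes_O \Lambda(\Gamma)$. We will see that for each Artin representation $\rho$ of $G$ there is a unique $\cL_p(\rho) \in \Frac(\overline{\Lambda})^\times$ which takes the value $\cL(\rho \otimes \chi)$ at almost every finite order character $\chi$ of $\Gamma$, and at every one if $\rho$ is monomial.

Let $S \subseteq \Lambda(G)$ be the Ore set of \cite{CFKSV} defined by $H$. Let $B(G)$ be the projective limit of the $p$-adic completions of the rings $\Lambda(G/N)_S$, where $N$ runs over the open subgroups of $H$ which are normal in $G$. Let $\tau : G \to \Gamma \subseteq \Lambda(\Gamma)^\times$ be the projection. A class $\zeta$ in $K_1(\Lambda(G)_S)$ or in $K_1(B(G))$ is called a \emph{$p$-adic $L$-function} if its determinant on $\rho \otimes \tau$ is $\cL_p(\rho)$ for every $\rho$.

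\begin{thm}
\begin{itemize}
 \item[i.] If {\rm (U)} holds then there is a $\zeta \in \Lambda(G)^\times$ with $\det \rho(\zeta) = \cL(\rho)$ for every Artin representation $\rho$ of $G$.
 \item[ii.] If $(\mu)$ holds and $H$ is finite then $K_1(\Lambda(G)_S)$ contains a $p$-adic $L$-function.
 \item[iii.] If $(\mu)$ holds and $G$ is pro-$p$ then $K_1(B(G))$ contains a $p$-adic $L$-function.
 \item[iv.] Let $G$ be a $p$-adic Lie group for which $(\mu)$ holds. Let $\xi \in K_1(\Lambda(G)_S)$ be a class whose determinant on $\rho \otimes \tau$ lies in $\cL_p(\rho)\overline{\Lambda}^\times$ for every monomial $\rho$. Then $u\xi$ is a $p$-adic $L$-function for some $u \in \Lambda(G)^\times$.
\end{itemize}
\end{thm}

If $\xi$ is a characteristic element of the Selmer complex then iv.\ says that the commutative main conjectures over the finite layers imply the noncommutative one. We do not prove these commutative main conjectures. Without them or (U) we reach, for infinite $H$, only the completion $B(G)$ of $\Lambda(G)_S$.

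The congruences behind the theorem need neither (U) nor ($\mu$). For $F/K$ finite and unramified outside $\Sigma$ let $\cC_F$ be the Galois group of the maximal abelian extension of $F$ unramified outside $\Sigma$. The numbers $\cL(\Ind \chi)$ are the integrals of a measure $\zeta_F$ on $\cC_F$. Let $W$ be any $p$-group of automorphisms of $F/K$, and let $D \subseteq \cC_F$ be open, closed, and $W$-stable. We will show that, up to a Frobenius twist, the function
\begin{equation*}
 w \longmapsto \zeta_{F^w}(\ver^{-1}(D))
\end{equation*}
is an $O$-linear combination of permutation characters of $W$. For $|W| = p$ this is the transfer congruence.

Measures like $\zeta_F$ are due to Colmez and Schneps (\cite{CS}) in special cases and to Kings and Sprang (\cite{KS}) in general; see also \cite{Flo}. We construct them anew by writing $L$-values as sums of products of Eisenstein series indexed by cones. That idea goes back to Sczech and Colmez (\cite{Col}), and our theta form is a variant of the one used by Bergeron, Charollois, and Garc\'ia (\cite{BCG}). The new point is to obtain the cones for all the fields $F^w$ at once, as the fixed points of one equivariant map into a join. The congruences then come from those between the mapping degrees on the fixed point sets.

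Section 1 collects three sources of permutation characters. In section 2 we characterize the image of $\DET$ in their terms. Section 3 contains the cone formula, and section 4 the congruences. In section 5 we deduce the theorem, compare it with \cite{CFKSV}, and give an unconditional example.

\section{Permutation characters}

Let $W$ be a finite $p$-group and $\Fr$ the Frobenius of $O$. For $w \in W$ of order $|w| = p^r$ we put $\Fr_w := \Fr^r$. Let $A$ be a multiplicative $W$-module. An \emph{elementary function} for $A$ is a function
\begin{equation*}
 W \longrightarrow \Z[A]\ , \qquad w \longmapsto \sum_{s \in I^w} a(s)\ ,
\end{equation*}
where $I$ is a finite $W$-set and $a : I \to A$ is equivariant. Products of elementary functions are elementary.

For $A = 1$ these functions are the permutation characters, and we let $\cP(W)$ denote their $O$-span. It is a finite, hence closed, $O$-subalgebra of $\Map(W,O)$. The values of any of its elements are congruent to each other modulo $p$. Therefore $\cP(W)$ is a complete local ring with residue field $\Fb$.

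Our first source is a weighted form of P\'olya's count of colourings.

\begin{lemma}\label{polya}
Let $I$ be a finite $W$-set, $X$ a finite set, $\nu : X \to O$ a map, and $D \subseteq X^I$ a $W$-stable subset. Then $\cP(W)$ contains the function
\begin{equation*}
 w \longmapsto \sum_{z \in D^w}\ \prod_{o \in \langle w \rangle \backslash I} \Fr^{\log_p |o|}(\nu(z_o)) \ .
\end{equation*}
\end{lemma}
\begin{proof}
Finite sums of roots of unity are dense in $O$, so we may assume that each $\nu(x)$ is such a sum. Splitting each $x$ into several points, and replacing $D$ by its preimage, we may assume that each $\nu(x)$ is a root of unity. The product then equals $\prod_{i \in I} \nu(z_i)$, which depends only on the $W$-orbit of $z$.
\end{proof}

Taking a point for $X$ we see that $\cP(W)$ contains
\begin{equation}\label{f:powers}
 w \mapsto u^{|\langle w \rangle \backslash I|} \quad\textrm{for $u \in \Z_p$} \qquad\textrm{and}\qquad w \mapsto \Fr_w(u^{|W|/|w|}) \quad\textrm{for $u \in O$.}
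\end{equation}

The second source is Segal's identification of the zeroth equivariant stable stem with the Burnside ring (cf.\ \cite{tD} \S8.5). We need the following consequence.

\begin{lemma}\label{degree}
Let $Y^+$ be the one point compactification of a finite dimensional real representation $Y$ of $W$, and let $g : Y^+ \to Y^+$ be a pointed $W$-map. The function which sends $w$ to the degree of $g$ on $(Y^w)^+$ lies in $\cP(W)$.
\end{lemma}

For $a \in \C_p^\times$ we put $\langle a \rangle := a \cdot |a|_p$, the real number $|a|_p$ being viewed in $\C \cong \C_p$. This is a homomorphism into the $p$-adic units.

\begin{lemma}\label{resolvent}
Let $J$ be a finite free $W$-set and $M$ a $W$-automorphism of $\overline{\Q}_p^J$. Suppose that each Galois conjugate of $M$ over $\Q_p$ has the form $\pi M$ with a permutation matrix $\pi$. Let $M^w$ be the restriction of $M$ to the $w$-invariants. Then $d(w) := \Fr_w \langle \det M^w \rangle$ defines an element of $\cP(W)$.
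\end{lemma}
\begin{proof}
\textit{Step 1:} The matrix $N := M^t M$ is a $W$-automorphism of $\Q_p^J$, and $(\det M^w)^2 = \det N^w$. Hence $\langle \det M^w \rangle \in O^\times$ and $d(w)^2 = \langle \det N^w \rangle$. The endomorphism ring of a simple $\Q_p[W]$-module $V$ is a field $L_V = \Q_p(\mu_{p^i})$, and $V$ is defined over $\Q$ (\cite{Roq}). Decomposing $\Q_p^J$ into isotypic parts we find $a_V \in L_V^\times$ with
\begin{equation*}
 \det N^w = \prod_V N_{L_V/\Q_p}(a_V)^{\dim_{L_V} V^w} \ .
\end{equation*}
For $i \geq 1$ the norm group of $L_V$ is $p^\Z(1 + p^i\Z_p)$. So in all cases $\langle N_{L_V/\Q_p}(a_V) \rangle = u_V^{[L_V:\Q_p]}$ with $u_V \in \Z_p^\times$, and $d(w)^2 = \prod_V u_V^{\dim_{\Q_p} V^w}$. By the theorem of Ritter and Segal (\cite{Seg}) each $V$ is a virtual permutation representation. Therefore $d^2 \in \cP(W)^\times$ by \eqref{f:powers}.

\textit{Step 2:} By Hensel's lemma it remains to show that $d(w) \equiv d(1) \bmod p$. Put $q := |w|$, and let $M_\chi$ be the restriction of $M$ to the eigenspace of a character $\chi$ of the group generated by $w$. Each $\pi$ commutes with $W$. It acts on this eigenspace by a monomial matrix whose nonzero entries are $q$-th roots of unity and whose underlying permutation does not depend on $\chi$. Hence $a_\chi := (\det M_\chi/\det M^w)^q$ is a Galois equivariant function of $\chi$. It follows that
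\begin{equation*}
 \big( \det M/(\det M^w)^q \big)^q = \prod_{\chi \neq 1} a_\chi
\end{equation*}
is a product of norms from fields $\Q_p(\mu_{p^i})$ with $i \geq 1$. Thus $\langle \det M \rangle \equiv \langle \det M^w \rangle^q \equiv d(w) \bmod p$.
\end{proof}

\section{The image of the determinant map}

Unless stated otherwise, $G$ is in this section a profinite group with a finite normal subgroup $H$ such that $\Gamma := G/H$ is either trivial or isomorphic to $\Z_p$. We will prove a variant of the criteria in \cite{RW} and \cite{Kak} which suits our congruences and our coefficients. The induction along a central commutator comes from \cite{Oli} Thm.\ 6.6. The use of a congruence to make the logarithm integral in such an induction comes from \cite{RW}.

Let $Z \subseteq G$ be an open central subgroup with $Z \cap H = 1$. The ring $\Lambda(G)_S$ arises by inverting $\Lambda(Z) \setminus p\Lambda(Z)$, and $B(G)$ is its $p$-adic completion. For finite $G$ both are equal to $O[G]$. The ring $B(G)$ is semi-local, so its units surject onto $K_1(B(G))$; we write $\fJ$ for its radical. It is free over the complete discrete valuation ring $R := B(Z)$. As a basis we take the preimage $T \subseteq G$ of a set of representatives for $\Gamma/Z$. This basis is stable under conjugation and under multiplication by $H$.

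The field $\cQ := \overline{O} \otimes_O B(\Gamma)[\frac1p]$ is a union of complete discretely valued fields with residue field $\kappa := B(\Gamma)/pB(\Gamma)$. Let $R_G$ be the ring of virtual Artin representations of $G$. We have the homomorphism
\begin{equation*}
 \DET : K_1(B(G)) \longrightarrow \Hom(R_G,\cQ^\times)\ , \qquad \DET(y)(\rho) := \det\big((\rho \otimes \tau)(y)\big) \ .
\end{equation*}
For an open subgroup $U$, a finite order character $\chi$ of $U$, and $x \in B(U^{\mathrm{ab}})$ we put $x(\chi) := (\chi\tau)(x)$. If $Z \subseteq U$ then $x$ is determined by its values at the characters of $U/Z$.

Let $A \subseteq U$ be open subgroups such that $A$ is normal in $U$ and $W := U/A$ is a $p$-group. For $w \in W$ let $A_w \subseteq U$ be the preimage of the subgroup generated by $w$. The transfer $A_w^{\mathrm{ab}} \to A^{\mathrm{ab}}$ together with $\Fr_w$ induces a ring homomorphism $\ver_w : B(A_w^{\mathrm{ab}}) \to B(A^{\mathrm{ab}})$. We call $f \in \Hom(R_G,\cQ^\times)$ \emph{admissible} if it has the following two properties.
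\begin{itemize}
 \item[(A)] For each open $U \subseteq G$ there is an $x_U \in B(U^{\mathrm{ab}})^\times$ with $x_U(\chi) = f(\Ind_U^G \chi)$ for all $\chi$.
 \item[(C)] For each pair $A \subseteq U$ as above, and $Z \subseteq A$, the function $w \mapsto \ver_w(x_{A_w})$ lies in the $R$-span of the elementary functions for $A^{\mathrm{ab}}$.
\end{itemize}
The span in (C) does not depend on $Z$. It is a finite $R$-algebra and so contains the inverse of each of its elements which has unit values. Hence the admissible $f$ form a group. Admissibility passes to quotients of $G$, and to open subgroups $V$ by $f \mapsto f \circ \Ind_V^G$. By Brauer's theorem $R_G$ is generated by the $\Ind_U^G \chi$ with $Z \subseteq U$, so an admissible $f$ is determined by its restriction to $R_{G/Z}$.

Write $B(A^{\mathrm{ab}}) = \bigoplus Ra$, with $a$ running over representatives of $A^{\mathrm{ab}}/Z$. For any finite $W$-set $I$ the sum $\sum_w |I^w|$ is divisible by $|W|$. Therefore (C) implies:
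\begin{equation}\label{f:burnside}
 \textrm{If $a$ is fixed by $W$ then its coefficient in $\textstyle\sum_{w \in W} \ver_w(x_{A_w})$ lies in $|W|R$.}
\end{equation}

\begin{lemma}\label{necessary}
$\DET(y)$ is admissible for every $y \in K_1(B(G))$.
\end{lemma}
\begin{proof}
For any $y \in B(G)$ let $\theta_V(y)$ be the determinant of right multiplication by $y$ on the free $B(V^{\mathrm{ab}})$-module $B(V^{\mathrm{ab}}) \otimes_{B(V)} B(G)$. For a unit $y$ property (A) holds with $x_V = \theta_V(y)$. Using the norm map on $K_1$ we may assume in (C) that $U = G$.

We show that $\Theta(y) : w \mapsto \ver_w \theta_{A_w}(y)$ lies in the required span for all $y \in B(G)$. The map $\Theta$ is multiplicative and continuous, so it suffices to show that $\Theta(\Lambda(G))$ lies in the $\Lambda(Z)$-span of the elementary functions. That span is closed. We may therefore assume that $y = 1 - \sum_i \epsilon_i g_i$ with roots of unity $\epsilon_i \in O$ and $g_i \in G$.

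Adjoin a variable $t$ and put $\ver_w(t) := t^{|w|}$. It is enough to show that the coefficients of the polynomial $\Theta(1 - t\sum_i \epsilon_i g_i)$ are $O$-linear combinations of elementary functions. By successive approximation $1 - t\sum_i \epsilon_i g_i$ is a $t$-adically convergent product of factors $(1 - sg)^{\pm 1}$, where $g \in G$ and $s = \epsilon t^m$ with a root of unity $\epsilon$. So it suffices to treat $(1-sg)^{-1}$. Note that $\ver_w(s) = s^{|w|}$.

For an orbit $o$ of $g$ on $V \backslash G$, through $Vx$, we put $a(o) := xg^{|o|}x^{-1} \in V^{\mathrm{ab}}$. Then
\begin{equation*}
 \theta_V(1 - sg) = \prod_o \big(1 - s^{|o|}a(o)\big) \ .
\end{equation*}
The group $W$ acts on the set $I$ of orbits on $A \backslash G$, and $a : I \to A^{\mathrm{ab}}$ is equivariant. The $o \in I$ above a given orbit $o'$ on $A_w \backslash G$ are permuted transitively by $w$. The evaluation formula for the transfer gives
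\begin{equation*}
 \ver_w\big(s^{|o'|}a(o')\big) = \prod_{o \mapsto o'} s^{|o|}a(o) \ .
\end{equation*}
Hence $\Theta(1-sg)^{-1}(w)$ is the sum of the monomials $\prod_o (s^{|o|}a(o))^{n_o}$ over all $w$-fixed families $(n_o) \in \Z_{\geq 0}^I$. In this series each power of $s$ has an elementary function as its coefficient.
\end{proof}

\begin{lemma}\label{lifting}
Let $G$ be pro-$p$. Let $c \in H$ be central of order $p$, and suppose that $c$ is either a commutator or not contained in $[G,G]$. Let $f$ be admissible, and let $\bar{y} \in B(G/\langle c \rangle)^\times$ satisfy $\DET(\bar{y}) = f|R_{G/\langle c \rangle}$. Then $\bar{y}$ lifts to a unit $y \in B(G)$ with $\DET(y) = f$.
\end{lemma}
\begin{proof}
The ring $B(G)$ is local with residue field $\kappa$. By Lemma \ref{necessary} we may divide by any lift and assume that $\bar{y} = 1$. In this proof all subgroups $U$ contain $Z$ and $c$. Then $x_U \in 1 + (1-c)B(U^{\mathrm{ab}})$. Every irreducible representation of $G$ is induced from a character of such a $U$. In particular the values of $f$ are principal units.

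For a primitive $p$-th root of unity $\epsilon$ the numbers $(1-\epsilon)^{m-1}/m$ are integral and tend to zero. Their residue is $1$ for $m = 1$, is $-1$ for $m = p$, and is $0$ otherwise. Lifting them to $\Z_p[\langle c \rangle]$ we obtain a power series $\Psi(b) = b + \ldots$ with
\begin{equation*}
 \log(1 - (1-c)b) = -(1-c)\Psi(b) \qquad\textrm{for all $b \in B(G)$.}
\end{equation*}
It maps $\fJ$ bijectively onto itself and induces $\wp(b) := b - b^p$ on $\kappa$.

\textit{Step 1:} We show that there is a $\beta \in B(G)$ with
\begin{equation}\label{f:beta}
 \log f(\rho) = -\tr (\rho \otimes \tau)((1-c)\beta) \qquad\textrm{for all $\rho \in R_{G/Z}$.}
\end{equation}
The bijection $T \to G/Z$ respects conjugation. So there are unique $l_g \in \cQ$, indexed by the conjugacy classes in $T$, such that $\log f(\rho) = \sum l_g \tau(g) \tr \rho(g)$.

Fix $g \in T$, with centralizer $C$. Put $A := \langle g,c \rangle Z$ and $W := C/A$. Inducing the characteristic function of $g$ from $A/Z$ to $G/Z$ gives $|W|$ times the characteristic function of its class. Hence the coefficient of $g$ in $\log x_A$ is $|W|l_g$. For $w \neq 1$ we have $\ver_w(c) = c^{|w|} = 1$ and therefore $\ver_w(x_{A_w}) = 1$. As $W$ acts trivially on $A$, \eqref{f:burnside} shows that $x_A - 1 \in |W|B(A)$. The ring $B(A)/(1-c)$ is torsionfree, so $x_A - 1 \in |W|(1-c)B(A)$. Thus $\log x_A \in |W|B(A)$ and $l_g \in R$.

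Since $f$ is trivial on $R_{G/\langle c \rangle}$, the sum of the $l_g$ over the classes above any given class of $G/\langle c \rangle$ vanishes. This gives \eqref{f:beta}.

\textit{Step 2:} We show that $\beta$ can be chosen with residue in $\wp(\kappa)$. If $\Gamma = 1$ then $\wp(\kappa) = \kappa$. If $c \notin [G,G]$ we write $x_G = 1 - (1-c)b$. Then $(1-c)(\beta - \Psi(b)) = 0$ in the local ring $B(G^{\mathrm{ab}})$, in which $c \neq 1$. So $\beta$ and $\Psi(b)$ have the same residue.

There remains the case where $c = [g,h]$ and $\Gamma \cong \Z_p$. Let $\gamma$ generate $\Gamma$. Multiplying $g$ by an element of $Z$ we may assume that $\tau(g)$ generates $\Gamma^q$ for some power $q$ of $p$. For $i \in \Z_p^\times$ the elements $g^i$ and $g^ic$ are conjugate, so we may alter $\beta$ by $R$-multiples of the $g^i$. The $R$-span of $\Gamma^{pq}$ in $\kappa$ is a closed subfield and hence contains $\kappa^{pq}$. The residue of $\beta$ can therefore be altered by the $q$-th power of any element of $\kappa_0 := \sum_{i=1}^{p-1} \gamma^i \kappa^p$. Since $b^q \equiv b \bmod \wp(\kappa)$, it suffices to show that $\kappa = \wp(\kappa) + \kappa_0$.

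The group $\kappa_0$ is the kernel of the additive map $\partial : \sum_{i=0}^{p-1} \gamma^i b_i^p \mapsto b_0$. So we need the surjectivity of $\partial \wp = \partial - 1$. With $t := \gamma - 1$ we have $\kappa = \Fb((t))$ and
\begin{equation*}
 \partial(\alpha t^{pm+r}) = (-1)^r \alpha^{1/p} t^m \qquad\textrm{for $\alpha \in \Fb$ and $0 \leq r < p$.}
\end{equation*}
Thus $\partial$ lowers every pole order greater than one, and $(\partial - 1)(\alpha/t) = (\alpha^{1/p} - \alpha)/t$. Modulo the image of $\partial - 1$ every element therefore lies in $\Fb[[t]]$. Both $\wp$ and $\partial$ map this ring onto itself, which proves the surjectivity.

\textit{Step 3:} We can now write $\beta = \Psi(b_1) + \Psi(b_2)$ with $b_2 \in \fJ$. Dividing $f$ by the determinant of $(1 - (1-c)b_1)(1 - (1-c)b_2)$ we achieve that $\log x_U = 0$ for all $U$.

We claim that then $x_U$ is a power of $c$. Write $x_U = 1 - (1-c)b$, and suppose that $c \neq 1$ in $U^{\mathrm{ab}}$. From $(1-c)\Psi(b) = 0$ we see that the residue of $b$ lies in $\mathbb{F}_p$. After multiplying $x_U$ by a power of $c$ this residue is zero. Then $\Psi(b)$ is $b$ times a unit, so $(1-c)b = 0$, as claimed.

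Dividing $f$ by a power of $\DET(c)$ we may assume in addition that $x_G = 1$. Let $U$ have index $p$ in a subgroup $U'$ with $x_{U'} = 1$. By \eqref{f:burnside} the coefficient of $1$ in $x_U + p - 1$ is divisible by $p$, which forces $x_U = 1$. By induction on the index all $x_U$ are trivial, and $f = 1$.
\end{proof}

\begin{proposition}\label{pro-p}
Let $G$ be a finitely generated pro-$p$-group and $H$ a closed normal subgroup, possibly infinite, with $G/H$ trivial or isomorphic to $\Z_p$. Suppose that $f \in \Hom(R_G,\cQ^\times)$ is admissible on $G/N$ for each open subgroup $N$ of $H$ which is normal in $G$. Then $f = \DET(y)$ for a unit $y$ of $B(G) = \varprojlim B(G/N)$.
\end{proposition}
\begin{proof}
On the abelian group $G/H$ the assertion is (A). It therefore suffices to find a chain of normal subgroups descending from $H$, with trivial intersection, to each step of which Lemma \ref{lifting} applies.

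Let $G = M_0 \supseteq M_1 \supseteq \ldots$ be the lower central $p$-series, and put $N_i := [M_i,G]$. The group $N_i/N_{i+1}$ is central in $G/N_{i+1}$. It is finite, elementary abelian, and generated by commutators. The group $(M_i \cap H)/N_i$ is finitely generated and central in $G/N_i$. Choose an increasing sequence $(a_i)$ such that $N_i' := (M_i \cap H)^{p^{a_i}}N_i$ is torsionfree modulo $N_i$. Since $[G,G]/N_i$ is finite we have $N_i' \cap [G,G] = N_i$. Now refine
\begin{equation*}
 H \supseteq N_0' \supseteq N_1'N_0 \supseteq N_1' \supseteq N_2'N_1 \supseteq N_2' \supseteq \ldots
\end{equation*}
into steps of order $p$. Between $N_{i+1}'N_i$ and $N_{i+1}'$ we use a basis consisting of commutators. Each remaining step meets the commutator subgroup of the corresponding quotient trivially.
\end{proof}

We return to the case where $H$ is finite.

\begin{proposition}\label{criterion}
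The image of $\DET$ is the group of admissible homomorphisms.
\end{proposition}
\begin{proof}
Let $f$ be admissible.

\textit{Step 1:} We apply the induction theorem of Witt and Berman (\cite{Ser} \S12.6) to $G/Z$ and the field $O[\frac1p]$. It gives an integer $m$ prime to $p$ and a relation $m \cdot 1 = \sum_V \Ind_V^G \vartheta_V$. Here each $V = \Delta \times P$ is the product of a cyclic group of order prime to $p$ and a pro-$p$-group, and $\vartheta_V$ is a virtual representation over $O$.

We have $B(V) = \prod_\eta B(P)$, where $\eta$ runs over the characters of $\Delta$. Since $\eta(\delta^{|w|}) = \Fr_w \eta(\delta)$, each $\rho \mapsto f(\Ind_V^G(\eta \otimes \rho))$ is admissible for $P$. By Prop.\ \ref{pro-p} the homomorphism $f \circ \Ind_V^G$ is a determinant. So is $\rho \mapsto f(\Ind_V^G(\vartheta_V \otimes \rho))$, because a representation $\vartheta$ of rank $r$ over $O$ defines the ring homomorphism $g \mapsto \vartheta(g)g$ from $B(V)$ to $M_r(B(V))$. Mapping these classes to $K_1(B(G))$ and multiplying them we see that $f^m$ is a determinant.

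\textit{Step 2:} Let $\bar{f} : R_{G/Z} \to \kappa^\times$ be the reduction of $f$, and let $I \subseteq R_{G/Z}$ be the kernel of the decomposition map. The group $I$ is generated by the $\Ind_U^G(\chi - \chi')$ with congruent characters $\chi$ and $\chi'$. Indeed, Brauer's theorem reduces this to nilpotent groups and then to $p$-groups, where it follows from monomiality by induction on the index. So $\bar{f}$ is trivial on $I$, by (A).

The map $g \mapsto \tau(g)\,gZ$ identifies $B(G) \otimes_R \kappa$ with $\kappa[G/Z]$. The extension $\kappa$ of $R/pR$ is finite and purely inseparable, and the finite extensions of $R/pR$ have trivial Brauer group. Hence the reduction of $\DET$,
\begin{equation*}
 K_1(B(G)/\fJ) \longrightarrow K_1(\kappa[G/Z]/\mathrm{rad}) = \Hom(R_{G/Z}/I,\kappa^\times) \ ,
\end{equation*}
is a product of inclusions $\kappa'^\times \subseteq \kappa^\times$ for fields $\kappa'$ between $R/pR$ and $\kappa$. It is injective, and its cokernel is killed by a power of $p$. Its image contains $\bar{f}^m$ and therefore $\bar{f}$. So we may assume that $\bar{f} = 1$.

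By the injectivity we then have $f^m = \DET(y)$ with a matrix $y \equiv 1 \bmod \fJ$. The binomial series provides a root $y^{1/m}$. On $R_{G/Z}$ both $f$ and $\DET(y^{1/m})$ have values in the principal units, and they have the same $m$-th power. Hence they are equal.
\end{proof}

\begin{corollary}\label{limit}
Let $G$ be any countably based profinite group. If $f : R_G \to \overline{O}^\times$ is admissible on every finite quotient of $G$, then there is a $u \in \Lambda(G)^\times$ with $f(\rho) = \det \rho(u)$ for all $\rho$.
\end{corollary}
\begin{proof}
Prop.\ \ref{criterion} gives such a unit for each finite quotient $G'$. The group $K_1(O[G'])$ is the abelianization of $O[G']^\times$ (\cite{Vas}), and $\DET$ is injective on it since $SK_1(O[G']) = 0$ (\cite{IV}). So the unit is unique up to the commutator subgroup. The transition maps are surjective on units, hence on these commutator subgroups, and the units can be chosen compatibly.
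\end{proof}

\begin{lemma}\label{rational}
Let $H$ be finite and $\Gamma \cong \Z_p$. If $y \in K_1(B(G))$ is such that $\DET(y)$ has values in $\Frac(\overline{\Lambda})$, then $y$ comes from $K_1(\Lambda(G)_S)$.
\end{lemma}
\begin{proof}
Put $Q := \Lambda(G)_S[\frac1p]$ and $\widehat{Q} := B(G)[\frac1p]$. These are semisimple algebras over $\Frac \Lambda(Z)$ and $R[\frac1p]$, respectively. Both fields have characteristic zero and cohomological dimension two (\cite{Sai} Thm.\ 5.1, \cite{GO}). Over such a field the reduced norm identifies $K_1$ of a semisimple algebra with the units of its center (\cite{Sus} Cor.\ 24.9, \cite{Yan}).

Under $\widehat{Q} \otimes_R \cQ \cong \cQ[G/Z]$ the reduced norm of $y$ becomes the central element with components $\DET(y)(\rho)$. Its coordinates in the basis $T$ therefore lie in $R[\frac1p] \cap \Frac(\overline{\Lambda}) = \Frac \Lambda(Z)$. So the image of $y$ in $K_1(\widehat{Q})$ comes from $K_1(Q)$. We conclude by the exact Mayer--Vietoris sequence (\cite{Wei} V.7.5)
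\begin{equation*}
 K_1(\Lambda(G)_S) \longrightarrow K_1(B(G)) \oplus K_1(Q) \longrightarrow K_1(\widehat{Q}) \ . \qedhere
\end{equation*}
\end{proof}

\section{Eisenstein series and cones}

For a finite extension $F/k$ let $\A_F$ be the ring of finite adeles and $F_\p := F \otimes_k k_\p$. We write $N$ and $\Tr$ for the norm and the trace down to $k$. If $\phi$ is a Schwartz function on $\A_F$ then $\widehat{\phi}$ denotes its Fourier transform in the component $F_\p$ only, for the pairing $e(\Tr(xy))$ and the selfdual measure. We use the same notation on powers of $\A_k$. Put
\begin{equation*}
 X := \{ x \in \A_k : x_\p \neq 0 \ \textrm{and}\ x_{\pb} \neq 0 \}
\end{equation*}
and, for any compact open subset $D \subseteq X$,
\begin{equation*}
 \nu(D) := \Omega^{-1} \sum_{a \in k^\times} \widehat{1_D}(a)\, a^{-1}|a|^{-2s} \Big|_{s=0} \ .
\end{equation*}
The following is a form of Katz's measure in weight one.

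\begin{lemma}\label{katz}
$\nu(D) \in O$.
\end{lemma}
\begin{proof}
Let $a \in k^\times$. If we multiply $D$ by $a$ at $\p$ and by $a^{-1}$ elsewhere, then $\nu(D)$ is multiplied by the unit $\langle a \rangle$. So we may assume that $\widehat{1_D}$ is a function on $r^{-1}o_k/o_k = E_0[r]$ for some integer $r$.

Over $O$ there is an isomorphism $\iota : \mu_r \times \Z/r \cong E_0[r]$, compatible with the Weil pairing, which maps the $p$-parts of the two factors to the $\p$-part and the $\pb$-part, respectively. In these coordinates we write
\begin{equation*}
 \widehat{1_D}(\epsilon,b) = r^{-1} \sum_{d \bmod r} m(d,b)\, \epsilon^{-d} \ .
\end{equation*}
At $\p$ the passage to $m$ undoes the Fourier transform, and away from $p$ it only involves roots of unity in $O$. Hence $m$ has values in $O$. Moreover $m(0,b) = m(d,0) = 0$ since $D \subseteq X$.

The series $\nu(D)$ is the value at $(E_0,\omega_0,\iota)$ of the Eisenstein series of weight one on $\Gamma(r)^{\mathrm{arith}}$ attached to $m$. By the Lipschitz formula its $q$-expansion is
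\begin{equation*}
 \sum_{d,b \geq 1} \big(m(-d,-b) - m(d,b)\big) q^{db/r} \ .
\end{equation*}
By the $q$-expansion principle this modular form is defined over $O$ (cf.\ \cite{Kz} \S2.2 and \S3.6).
\end{proof}

Now let $F/k$ have degree $n$, and put $J := \Hom_k(F,\C)$. We view $F$ inside $\C^J$. An element $a \in F^\times$ acts on $\cH := \R_{>0}^J$ through multiplication by $(|j(a)|^2)_j$, and hence on
\begin{equation*}
 Y := \cH/\R_{>0} \cong \R^J/\R \ .
\end{equation*}
Let $\cU$ be a torsionfree subgroup of finite index in the unit group of $F$ on which $N$ is trivial. It acts freely on $Y$, with compact quotient. Let $\phi$ be a $\cU$-invariant Schwartz function on $\A_F$.

Suppose that for each $j \in J$ we are given a $\cU$-set $\cV_j$ with an equivariant map to $F$. For $\sigma \in \prod_j \cV_j$ let $(\ell_j)_j$ denote its image in $F^J$. We assume for every $\sigma$:
\begin{itemize}
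 \item[--] The $\ell_j$ form a $k$-basis of $F$. We write $(\ell_j^\ast)$ for the dual basis under the trace form and $M_\sigma$ for the matrix $(j(\ell_i))_{j,i}$.
 \item[--] In the coordinates $z_j(a) := \Tr(\ell_j a)$ we have $\phi = c_\sigma \widehat{1_{D_\sigma}}$, with a constant $c_\sigma$ and a compact open subset $D_\sigma \subseteq X^J$.
\end{itemize}
Let $P$ be the join of the discrete sets $\cV_j$. Its top simplices are the $\sigma$, and barycentric coordinates identify the interior $\sigma^\circ$ of each with $Y$. Let $g : Y \to P$ be a continuous $\cU$-map. The image of a compact fundamental domain meets only finitely many open simplices, and $\cU$ permutes the simplices freely. So $g^{-1}(\sigma^\circ)$ is relatively compact, and it is empty for almost all $\sigma$ modulo $\cU$. Collapsing the complement of $\sigma^\circ$ to a point we obtain a pointed map $Y^+ \to Y^+$. We let $\deg(g,\sigma)$ be its degree.

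\begin{proposition}\label{cones}
We have
\begin{equation*}
 \Omega^{-n} \sum_{a \in F^\times/\cU} \frac{\phi(a)}{N(a)|N(a)|^{2s}} \bigg|_{s=0} = \sum_{\sigma \bmod \cU} \deg(g,\sigma) \cdot c_\sigma \det M_\sigma \cdot \nu^{\otimes J}(D_\sigma) \ .
\end{equation*}
\end{proposition}
\begin{proof}
We order $J$. For a hermitian form $h$ on $\C^J$ and $a \in \C^J$ let $\eta_j$ be the coefficients of the linear form $h(\cdot,a)$. For fixed $a$ they are linear functions of $h$. Consider the $n$-form
\begin{equation*}
 \omega_a := \exp(-h(a,a)) \bigwedge_j d\eta_j
\end{equation*}
on the space of hermitian forms. Since $h(a,a) = \sum_j \eta_j a_j$, it is the pullback of a holomorphic form of top degree, and so it is closed. Hence $\theta := \sum_{a \in F} \phi(a)\omega_a$ is a closed form on the cone of positive definite $h$. It is $\cU$-invariant since $N(\cU) = 1$.

Let $\Delta$ be the full simplex on the vertex set $\cH$, and let $P'$ be the join of $P$ and $\Delta$. The complex $P'$ is contractible, and $\cU$ acts freely on it. To a vertex $v$ we attach a form $h_v$: it is $\sum_j v_j|a_j|^2$ for $v \in \cH$, and $|\Tr(\ell a)|^2$ for a vertex of $P$ with image $\ell \in F$. For a simplex $(v_1,\ldots,v_m)$ of $P'$ with $m \geq n$, and $t \in \R_{>0}^m$, the form $h_t := \sum_i t_i h_{v_i}$ is positive definite.

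\textit{Step 1:} We estimate the pullback of $\theta$ to $\R_{>0}^m$. Each of its coefficients has the shape
\begin{equation}\label{f:theta}
 \sum_{a \in F} \phi(a)\, q(\bar{a}) \exp(-h_t(a,a))
\end{equation}
with a polynomial $q$ independent of $t$. Choose a $\sigma$ containing those $v_i$ which lie in $P$. Up to constant factors $h_t$ is bounded above and below by $\sum_j s_j|z_j|^2$, where $s_j$ is the sum of the $t_i$ with $v_i \in \cH \cup \cV_j$. Put $\alpha := \max s_j$ and $\beta := \min s_j$. Below $c$ and $C$ denote positive constants independent of $t$.

On the support of $\phi$ each $z_j(a)$ lies in a fixed lattice in $k$. It is nonzero because $X$ avoids $x_{\pb} = 0$. Therefore $h_t(a,a) \geq c\alpha$, and \eqref{f:theta} is bounded by $C(1+\beta^{-C})\exp(-c\alpha)$.

Next let $\beta = s_j \leq 1$. We sum first over each line $a_0 + k\ell_j^\ast$. On such a line $\phi$ is supported in a coset of a fixed lattice and is periodic under a fixed sublattice. Its mean is zero because $X$ avoids $x_\p = 0$. Write $a = a^\perp + u\ell_j^\ast$, with $a^\perp$ orthogonal to $\ell_j^\ast$ for $h_t$. Then $h_t(a,a) = h_t(a^\perp,a^\perp) + \beta'|u|^2$, with $\beta'$ comparable to $\beta$. Poisson summation in $u$ has no term at zero. It bounds the sum over the line by
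\begin{equation*}
 C \exp(-c/\beta)\, (1 + |a^\perp|)^C \exp(-c\beta|a^\perp|^2) \ .
\end{equation*}
Here $|a^\perp|$ is at least the euclidean distance of the line from the origin. Summing over the lines we bound \eqref{f:theta} by $C\exp(-c/\beta)$.

Combining the two estimates we find, for all $t$, the bound $C\exp(-c(\alpha + 1/\beta))$.

\textit{Step 2:} For a simplex with $n$ vertices let $I$ be the integral of $\theta$ over $\R_{>0}^n$. For a simplex with $n+1$ vertices apply Stokes' theorem to the box $[\delta,1/\delta]^{n+1}$, and let $\delta$ tend to zero. By Step 1 and dominated convergence, $I$ is a $\cU$-invariant $(n-1)$-cocycle on $P'$. Any two $\cU$-maps $Y \to P'$ are equivariantly homotopic. So the value of $I$ on the image of the fundamental class of $\cU \backslash Y$ is the same for all of them. We compute it in two ways.

For the map $g$ it is $\sum_{\sigma \bmod \cU} \deg(g,\sigma) I(\sigma)$. On the cone of $\sigma$ we have
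\begin{equation*}
 \omega_a = \det M_\sigma \bigwedge_j \overline{z_j(a)} \exp(-t_j|z_j(a)|^2)\, dt_j \ .
\end{equation*}
We decompose $D_\sigma$ into products of compact open subsets of $X$. The integral then splits into products of Mellin transforms, and $I(\sigma) = \Omega^n c_\sigma \det M_\sigma \cdot \nu^{\otimes J}(D_\sigma)$.

On the other hand take a $\cU$-map $Y \to \Delta$. Its composite with the tautological map $\Delta \to Y$ is equivariantly homotopic to the identity. On $\Delta$ the cocycle $I$ is the pullback of the form on $Y$ obtained by integrating $\theta|\cH$ along the rays. So the value in question is $\int_{\cU \backslash \cH} \theta$. A fundamental domain for $\cU$ in $\cH$ is covered by finitely many of our cones. By Step 1 the integral $\int_{\cU \backslash \cH} (\prod_j t_j)^s\, \theta$ is therefore entire in $s$. For large real part it unfolds to
\begin{equation*}
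 \Gamma(1+s)^n \sum_{a \in F^\times/\cU} \phi(a)\, \overline{N(a)}\, |N(a)|^{-2-2s} \ .
\end{equation*}
Setting $s = 0$ gives the assertion.
\end{proof}

\section{The congruences}

Let $F/K$ be finite and unramified outside $\Sigma$, and put $\psi_F := \psi \circ N_{F/K}$. The characters $|\psi_F(x)|_p$ and $|N(x_\p)|_p$ of $\A_F^\times$ agree on $F^\times$ and on an open subgroup, so they are equal.

A \emph{level} is a compact open subgroup $\cK \subseteq \ker(\psi_F)$ which is the product of a torsionfree group $\cK_\p \subseteq F_\p^\times$, a group at the other places above $\Sigma$, and the full unit groups outside $\Sigma$. Let $\cK^\sharp \subseteq \A_F$ be obtained from $\cK$ by replacing the unit groups outside $\Sigma$ by the rings of integers. Put $\Phi := \widehat{1_{\cK^\sharp}}$ and $\cU := F^\times \cap \cK$. The number
\begin{equation*}
 \mathcal{Z}(x) := \Omega^{-n}\psi_F(x)^{-1} \sum_{a \in F^\times/\cU} \frac{\Phi(xa)}{N(a)|N(a)|^{2s}} \bigg|_{s=0}
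\end{equation*}
depends only on the class $[x]$ of the idele $x$ in $\cC_\cK := \A_F^\times/F^\times\cK$.

For a character $\chi$ of $\cC_\cK$ the sum $\sum_{[x]} \chi(x)\mathcal{Z}(x)$ is $\Omega^{-n}$ times the value at $s = 0$ of the zeta integral of $\Phi$ against $\chi\psi_F^{-1}|\cdot|^s$, where $\cK$ has volume one. The factors outside $\Sigma$ give $L_\Sigma(\chi\psi_F^{-1},s)$. The factor at $\p$ is computed by Tate's local functional equation, and the remaining factor is one. The behaviour of local constants under induction (\cite{Tat} \S3) now shows that
\begin{equation*}
 \zeta_F := \lambda_F \sum_{[x] \in \cC_\cK} \mathcal{Z}(x)[x] \qquad\textrm{satisfies}\qquad \chi(\zeta_F) = \cL(\Ind \chi) \ .
\end{equation*}
Here the fourth root of unity $\lambda_F$ is the product of Langlands' constants for $F/K$ at the places above $\p$. In particular the $\zeta_F$ are compatible as the level shrinks. They define a distribution on $\cC_F = \varprojlim \cC_\cK$.

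For a cyclic local extension of odd degree Langlands' constant is $1$, since the nontrivial characters occur in inverse pairs and are even. By transitivity we obtain, for any automorphism $w$ of $F/K$ of $p$-power order,
\begin{equation}\label{f:lambda}
 \lambda_F = \lambda_{F^w}^{|w|} = \Fr_w(\lambda_{F^w}) \ .
\end{equation}
The transfer $\cC_{F^w} \to \cC_F$ is induced by the inclusion of ideles. As before, $\ver_w$ denotes its $\Fr_w$-semilinear extension to measures.

\begin{theorem}\label{congruences}
We have $\zeta_F \in \Lambda(\cC_F)$. Let $W$ be a $p$-group of automorphisms of $F/K$ and $A$ a finite quotient of the $W$-module $\cC_F$. Then the function $W \to O[A]$ given by $w \mapsto \ver_w(\zeta_{F^w})$ is an $O$-linear combination of elementary functions.
\end{theorem}
\begin{proof}
\textit{Step 1:} We choose the level. The group $W$ acts freely on $J$ by $wj := j \circ w^{-1}$. There is a $k$-basis $(b_j)_{j \in J}$ of $F$ such that $w(b_j) = b_{wj}$, all $\Tr(b_j)$ are nonzero, and all coordinates of $1$ are nonzero. Indeed, multiply a normal basis of $F/F^W$ of trace one by a sufficiently general basis of $F^W/k$.

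For a large integer $r$ we take, above $p$, the group
\begin{equation*}
 \cK_p = \cK_\p \times \cK_{\pb} := \exp\Big( p^r \sum_j (o_k \otimes \Z_p) b_j \Big) \ .
\end{equation*}
At the other places above $\Sigma$ we take the $r$-th higher unit groups. These levels $\cK$ are cofinal, so it suffices to treat $A = \cC_\cK$. For large $r$ each $\cK^w$ is a level for $F^w$. By continuity we also have, for large $r$:
\begin{itemize}
 \item[($\ast$)] Any elements $\ell_j \in b_j\cK_p$ form a basis of $F \otimes \Q_p$ over $k \otimes \Q_p$. In this basis all coordinates of all elements of $\cK_\p$ are nonzero. Moreover $\Tr(\ell_j y) \neq 0$ for all $j$ and all $y \in \cK_{\pb}$.
\end{itemize}
The $W$-module $\cK$ is cohomologically trivial. For $\cK_p$ is free over $\Z_p[W]$, the other factors above $\Sigma$ have order prime to $p$, and $F/K$ is unramified elsewhere. Hence a coset $x\cK$ which is fixed by a subgroup of $W$ contains an idele fixed by that subgroup.

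\textit{Step 2:} We construct the equivariant map. For $x \in \A_F^\times$ put $\cV_j(x) := F \cap x_pb_j\cK_p$. These sets are nonempty by weak approximation. Let $P(x)$ be their join. The group $\Pi := F^\times \rtimes W$ acts on the spaces
\begin{equation*}
 \widetilde{Y} := (\A_F^\times/\cK) \times Y \qquad\textrm{and}\qquad \widetilde{P} := \coprod_{x\cK} P(x) \ .
\end{equation*}
We claim that there is a $\Pi$-map $g : \widetilde{Y} \to \widetilde{P}$ over $\A_F^\times/\cK$.

The group $F^\times$ acts freely on $\widetilde{Y}$, and the quotient is a compact smooth $W$-manifold. By \cite{Ill} the space $\widetilde{Y}$ is therefore a $\Pi$-CW-complex. The stabilizer of a cell meets $F^\times$ trivially. By Hilbert's Theorem 90 each orbit of cells contains a cell whose stabilizer is a subgroup $W' \subseteq W$. Such a cell lies in $\{x\cK\} \times Y^{W'}$ for some $x$, so its dimension is at most $n/|W'| - 1$. On the other hand $P(x)^{W'}$ is a join of $n/|W'|$ nonempty sets and hence is $(n/|W'| - 2)$-connected. So $g$ can be constructed cell by cell.

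\textit{Step 3:} We apply the cone formula. Let $\sigma = (\ell_j)$ be a top simplex of $P(x)$. Let $D(x,\sigma)$ be the set of all $z \in \A_k^J$ such that
\begin{equation*}
 \sum_j z_j\ell_j \in x\cK^\sharp \ \textrm{at $\p$} \qquad\textrm{and}\qquad \sum_j z_j\ell_j^\ast \in x^{-1}\cK^\sharp \ \textrm{away from $\p$.}
\end{equation*}
By ($\ast$) it is a compact open subset of $X^J$. In the coordinates given by the basis $(\ell_j)$ the selfdual measure on $F_\p$ is $|\det M_\sigma|_p$ times the standard one. Therefore
\begin{equation*}
 \Phi(xa) = |\psi_F(x)|_p^{-1}\, |\det M_\sigma|_p\ \widehat{1_{D(x,\sigma)}}\big((\Tr(\ell_j a))_j\big) \ .
\end{equation*}
Let $\cS$ be the set of $F^\times$-orbits of pairs $(x\cK,\sigma)$. Prop.\ \ref{cones} gives, at level $\cK$,
\begin{equation}\label{f:zeta}
 \zeta_F = \lambda_F \sum_{(x,\sigma) \in \cS} \deg(g,\sigma) \cdot \langle \psi_F(x) \rangle^{-1} \cdot \langle \det M_\sigma \rangle \cdot \nu^{\otimes J}(D(x,\sigma)) \cdot [x] \ .
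\end{equation}
All factors lie in $O$, by Lemma \ref{katz} and since $(\det M_\sigma)^2 \in k$. This proves the first assertion.

\textit{Step 4:} We pass to the fixed points of an element $w \in W$. The set $J_w$ of orbits of $w$ on $J$ is $\Hom_k(F^w,\C)$. By Step 1 the space $\widetilde{Y}^w$ is the analogue of $\widetilde{Y}$ for the field $F^w$ and the level $\cK^w$.

Let $x$ be an idele of $F^w$. Then $P(x)^w$ is a join indexed by $J_w$. Its vertices are the $w$-orbits of vertices of $P(x)$, and we map each of them to the sum of its members in $F^w$. Its top simplices are the $\sigma^w$, for the $w$-fixed $\sigma = (\ell_j)$. The orbit sums of the $\ell_j$ form a basis of $F^w$. The orbit sums of the $\ell_j^\ast$ form the dual basis for the trace form of $F^w/k$. It follows that the matrix attached to $\sigma^w$ is $M_\sigma^w$, in the notation of Lemma \ref{resolvent}. It also follows that the set attached to $\sigma^w$ is $D(x,\sigma)^w \subseteq X^{J_w}$.

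So Step 3 applies to $F^w$ and the restriction $g^w$ of $g$. The group $F^\times$ acts freely on the pairs $(x\cK,\sigma)$. By Hilbert's Theorem 90 the $(F^w)^\times$-orbits of $w$-fixed pairs therefore correspond bijectively to $\cS^w$. Using \eqref{f:lambda} and the formula \eqref{f:zeta} for $F^w$ we arrive at
\begin{equation}\label{f:fixed}
 \ver_w(\zeta_{F^w}) = \lambda_F \sum_{s \in \cS^w} c_s(w)\, [x_s] \qquad\textrm{in $O[\cC_\cK]$.}
\end{equation}
Here, for any $w$-fixed representative $(x,\sigma)$ of $s$, we have $[x_s] = [x]$ and
\begin{equation*}
 c_s(w) = \deg(g^w,\sigma^w) \cdot \Fr_w \langle \psi_{F^w}(x) \rangle^{-1} \cdot \Fr_w \langle \det M_\sigma^w \rangle \cdot \Fr_w \nu^{\otimes J_w}(D(x,\sigma)^w) \ .
\end{equation*}
Only the finitely many $s$ whose open simplices meet the image of $g$ contribute.

\textit{Step 5:} Fix $s \in \cS$, with stabilizer $W_s$. By Hilbert's Theorem 90 and Step 1 it has a representative $(x,\sigma)$ in which both $x$ and $\sigma$ are fixed by $W_s$. We use this one representative for all $w \in W_s$. Then each of the four factors of $c_s$ lies in $\cP(W_s)$:
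\begin{itemize}
 \item[--] The first does by Lemma \ref{degree}, applied to the collapse map $Y^+ \to Y^+$ of $\sigma$. This map is $W_s$-equivariant and restricts to the collapse map of $\sigma^w$.
 \item[--] The second does by \eqref{f:powers}, since $\psi_{F^w}(x) = \psi_{F^{W_s}}(x)^{|W_s|/|w|}$.
 \item[--] The third does by Lemma \ref{resolvent}, since Galois conjugation permutes the rows of $M_\sigma$.
 \item[--] The fourth does by Lemma \ref{polya} and Lemma \ref{katz}. For this we choose finitely many disjoint compact open subsets of $X$ such that $D(x,\sigma)$ is a union of products of them.
\end{itemize}
Hence $c_s \in \cP(W_s)$. By transport of structure we have $c_{vs}(vwv^{-1}) = c_s(w)$ for $v \in W$. If $c_s$ is the character of a $W_s$-set $I$, the contribution of the orbit $Ws$ to \eqref{f:fixed} is therefore $\lambda_F$ times the elementary function of the map
\begin{equation*}
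 W \times_{W_s} I \longrightarrow \cC_\cK\ , \qquad (v,i) \longmapsto v[x_s] \ .
\end{equation*}
The general case follows by linearity.
\end{proof}

\section{$p$-adic $L$-functions}

We now prove the theorem of the introduction. The group $G$ is topologically finitely generated, since $\Sigma$ is finite. In case (U) we put $H := G$ and $\Gamma := 1$, so that both hypotheses can be treated together.

For an open subgroup $U \subseteq G$ with fixed field $F$ let $\zeta_U \in \Lambda(U^{\mathrm{ab}})$ be the image of $\zeta_F$. The element $\zeta_U(\chi) \in \overline{\Lambda}$ takes the value $\cL(\chi' \otimes \Ind_U^G \chi)$ at each finite order character $\chi'$ of $\Gamma$. Hence any isomorphism between two direct sums of monomial representations gives an identity between the corresponding products of the $\zeta_U(\chi)$.

\begin{lemma}\label{units}
Assume {\rm (U)} or $(\mu)$. Then every $\zeta_U(\chi)$ has absolute value one in $\cQ$.
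\end{lemma}
\begin{proof}
By hypothesis this holds for $\zeta_V(1)$. If $V' \subseteq V$ has index $p$ then $\zeta_{V'}(1)$ is the product of the $\zeta_V(\chi)$ over the characters of $V/V'$, and these all have the same residue. So by induction it holds for $\zeta_{V'}(1)$, for every open $V' \subseteq V$.

Given $U$ and $\chi$ we choose such a $V' \subseteq \ker(\chi)$ which is normal in $U$. By the theorem of Aramata and Brauer a positive multiple of $\Ind_{V'}^U 1 - 1$ is a sum of monomial characters. Twisting by $\chi$, the same is true for $\Ind_{V'}^U 1 - \chi$. Therefore $\zeta_U(\chi)$ divides a power of $\zeta_{V'}(1)$ in $\overline{\Lambda}$.
\end{proof}

By Brauer's theorem there is now a unique homomorphism $\cL_p : R_G \to \Frac(\overline{\Lambda})^\times$ with $\cL_p(\Ind_U^G \chi) = \zeta_U(\chi)$. It has the interpolation property described in the introduction. In case (U) it is equal to $\cL$.

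\begin{proposition}\label{admissible}
$\cL_p$ is admissible on $G/N$ for each open subgroup $N$ of $H$ which is normal in $G$.
\end{proposition}
\begin{proof}
We replace $G$ by $G/N$ and take $x_U := \zeta_U$. The norm of $x_U$ down to $R$ is a product of values $\zeta_U(\chi)$. So $x_U$ is a unit by Lemma \ref{units}, and (A) holds.

Consider a pair $A \subseteq U$ and a subgroup $Z \subseteq A$ as in (C). An element of $A^{\mathrm{ab}}$ has the same stabilizer in $W$ as its image in $A^{\mathrm{ab}}/Z^{p^m}$, because conjugation preserves the image in $\Gamma$. So elementary functions for this finite quotient lift to $A^{\mathrm{ab}}$. By Thm.\ \ref{congruences} the function $w \mapsto \ver_w(x_{A_w})$ lies in the closure of the $\Lambda(Z)$-span of the elementary functions. This span is closed, being a submodule of a finite $\Lambda(Z)$-module. Thus (C) holds.
\end{proof}

Part i.\ of the theorem now follows from Cor.\ \ref{limit}. Part ii.\ follows from Prop.\ \ref{criterion} and Lemma \ref{rational}, and part iii.\ from Prop.\ \ref{pro-p}.

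For iv.\ we use the device of Burns and Kato (cf.\ \cite{Kak}) and divide by the algebraic side. The homomorphism $f := \cL_p/\DET(\xi)$ has values in $\overline{\Lambda}^\times$. It is admissible on each $G/N$ by Prop.\ \ref{admissible} and Lemma \ref{necessary}. By Fourier inversion on $U^{\mathrm{ab}}/Z$ the coordinates of the associated elements $x_U^{\pm 1}$ lie in $R \cap \overline{\Lambda}[\frac1p] = \Lambda(Z)$. So $x_U \in \Lambda(U^{\mathrm{ab}})^\times$.

We claim that (C) holds with $\Lambda(Z)$ in place of $R$. Let $T$ be the $W$-stable basis of $B(A^{\mathrm{ab}})$ from section 2. Let $\cP_0 \subseteq \Map(W,O[T])$ be the $O$-span of the elementary functions whose map $a$ has values in $T$. The span in (C) is $R \otimes_O \cP_0$. Since $R/\Lambda(Z)$ is flat over $O$, its intersection with $\Map(W,\Lambda(A^{\mathrm{ab}}))$ is $\Lambda(Z) \otimes_O \cP_0$, as claimed.

Let $f_0(\rho)$ be the value of $f(\rho)$ at the trivial character of $\Gamma$. By what we have shown, $f_0$ is admissible on every finite quotient of $G$. Cor.\ \ref{limit} provides a $u \in \Lambda(G)^\times$ with $\det \rho(u) = f_0(\rho)$. By (A) the value of $f(\rho)$ at a finite order character $\chi$ of $\Gamma$ is $f_0(\rho \otimes \chi)$. Hence $\DET(u) = f$ and $\DET(u\xi) = \cL_p$. The proof of the theorem is complete.

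\medskip

\textit{Elliptic curves over $\Q$}: Let $E/\Q$ have complex multiplication by $o_k$ and good reduction at $p$. We take $K = k$, $E_0 = E$ with a N\'eron differential, and the Hecke character $\psi$ of $E$. Let $\alpha := \psi(\pb)$ be the unit root of Frobenius and $\beta := \psi(\p)$. Suppose that $\Sigma$ is stable under conjugation and that our extension is Galois over $\Q$, with group $\mathcal{G} \supseteq G$. For an Artin representation $\rho$ of $\mathcal{G}$, with Euler polynomial $P_p(\rho,\cdot)$ and conductor exponent $a(\rho)$ at $p$, the definition of $\cL$ reads
\begin{equation*}
 \cL(\rho|G) = \frac{L_\Sigma(E,\rho,1)}{\Omega^{\dim \rho}} \cdot \varepsilon_p(\rho^\ast,0)\, \alpha^{-a(\rho)}\, \frac{P_p(\rho^\ast,\alpha^{-1})}{P_p(\rho,\beta^{-1})} \ .
\end{equation*}
Let $\Omega_\pm$ be the real and the imaginary period of $E$, and let $c \in \mathcal{G}$ be a complex conjugation. The ratios $\Omega/\Omega_\pm$ are $p$-adic units. We map our classes from $G$ to $\mathcal{G}$, taking $\Gamma$ cyclotomic in case ($\mu$), and multiply them by the unit $\frac{\Omega}{\Omega_+}\frac{1+c}{2} + \frac{\Omega}{\Omega_-}\frac{1-c}{2}$. This replaces $\Omega^{\dim \rho}$ by $\Omega_+^{d^+(\rho)}\Omega_-^{d^-(\rho)}$, where $d^\pm(\rho)$ are the dimensions of the eigenspaces of $c$. Up to the normalization of Frobenius, the result is the interpolation formula of \cite{CFKSV} Conj.\ 5.7, with the Euler factors in $\Sigma$ removed and with coefficients in $O$.

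\medskip

\textit{The example of the curve $y^2 = x^3 - x$}: Here $K = k = \Q(i)$, the prime $p \equiv 1 \bmod 4$ is arbitrary, and $L(E,1) = \Omega/4$. Let $\Sigma$ consist of the places above $2p$ and of any finite set of further places $v$ such that $p$ does not divide $|E(\mathbb{F}_v)|$. Then
\begin{equation*}
 \cL(1) = \tfrac14\, (1 - \alpha^{-1})^2 \prod_{v \in \Sigma,\, v \nmid 2p} (1 - \psi(v)^{-1}) \ .
\end{equation*}
The number $|E(\mathbb{F}_p)| = (1-\alpha)(1-\beta)$ is divisible by $4$ and smaller than $4p$, so it is prime to $p$. Hence $\cL(1)$ is a unit, and (U) holds for the maximal pro-$p$ extension of $k$ unramified outside $\Sigma$.

The Galois group $G$ of this extension surjects onto that of the maximal pro-$p$ extension unramified outside $p$. The latter group has two generators, by class field theory, and Euler characteristic $-1$, so it is free of rank two. Thus every pro-$p$ $p$-adic Lie group with two generators is a quotient of $G$. By part i.\ of the theorem the values $\cL(\rho)$, for all Artin representations $\rho$ of $G$, are the determinants of one unit of $\Lambda(G)$.

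\end{document}
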